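\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,mathtools,mathpazo}
\usepackage[colorlinks]{hyperref}

\title[Orthogonality relations and Paschke's conjecture]{Orthogonality relations in tempered representations of free groups with application to Paschke's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\boldsymbol{1}}
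\newcommand{\bd}{\partial}
\newcommand{\Cr}{C^{*}_{r}(\Gamma)}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\begin{abstract}
  We prove Paschke's conjecture that a nonzero element of the complex group algebra of a finitely generated free group lies in the left kernel of only finitely many pure states of the reduced \(C^{*}\)-algebra. Their number is at most the diameter of the support of the element, and at most one if the element is irreducible. The proof rests on exact orthogonality relations, obtained from a boundary realization. As an application, we show that every non-scalar self-adjoint element of the group algebra has abelian commutant in the free group factor.
\end{abstract}

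\maketitle

\section{Introduction}
\label{sec:introduction}

A nonzero Laurent polynomial \(x=\sum_{j=p}^{p+d}c_{j}z^{j}\) has at most \(d\) zeros on the unit circle. The points of the circle are the irreducible unitary representations \(\pi\) of \(\ZZ\), so this fact can be written as
\begin{equation*}
  \sum_{\pi}\dim\ker\pi(x)\leq\diam(\supp x).
\end{equation*}
If \(\ZZ\) is replaced by a non-abelian free group \(\Gamma\) of finite rank, nothing of the kind survives, since a generator has fixed vectors in uncountably many irreducible representations. One may, however, restrict the sum to the \emph{tempered} representations, i.e.\ those which extend to the reduced \(C^{*}\)-algebra \(\Cr\). For \(\ZZ\) this is no restriction at all.

A unit vector in \(\ker\pi(x)\), with \(\pi\) tempered and irreducible, defines a pure state \(\phi\) of \(\Cr\) such that \(\phi(x^{*}x)=0\). One then says that \(x\) lies in the \emph{left kernel} of \(\phi\). In \cite{Paschke2001}, Paschke proposed the following.

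\begin{conjecture}
  A nonzero element of \(\CC\Gamma\) lies in the left kernel of only finitely many pure states of \(\Cr\).
\end{conjecture}

This contains two assertions: only finitely many irreducible tempered representations have a vector annihilated by \(x\), and in each of them this vector is unique up to a scalar. Paschke verified the conjecture for polynomials in a single generator \cite{Paschke2001}. In \cite{Paschke2002} he constructed irreducible tempered representations in which a given linear combination of the generators has a given eigenvalue, and conjectured that they are unique. Kuhn and Steger \cite{KuhnSteger2003} treated the elements \(t-\mu\), where \(\mu\) is a symmetric positive combination of the generators and their inverses, and \(t\) is an endpoint of its spectrum. We are not aware of further cases in the literature.

In this paper we prove both conjectures of Paschke, and show that the bound for \(\ZZ\) holds for \(\Gamma\) without any change. Let \(\Omega(x)\) be the largest number of factors in a factorization of \(x\) into non-units of \(\CC\Gamma\), and call \(x\) \emph{irreducible} if \(\Omega(x)=1\). Diameters are measured in the word metric of a free basis.

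\begin{theorem*}
  Let \(x\in\CC\Gamma\) be nonzero. Then \(x\) lies in the left kernel of at most \(\Omega(x)\) pure states of \(\Cr\), and \(\Omega(x)\leq\diam(\supp x)\). The corresponding representations are pairwise inequivalent, and every state with \(x\) in its left kernel is a convex combination of these pure states. If \(x\) is irreducible and not invertible in \(\Cr\), there is exactly one such state.
\end{theorem*}

The bound is attained for every value of the diameter. We also prove a finiteness theorem for matrices over \(\CC\Gamma\), which covers periodic operators on trees and extends to virtually free groups.

As an application, we obtain a Plancherel decomposition adapted to an arbitrary self-adjoint element of \(\CC\Gamma\). Such decompositions were found by Pytlik \cite{Pytlik1981} and by Fig\`a-Talamanca and Picardello \cite{FTP1982} for the simple random walk, and by Fig\`a-Talamanca and Steger \cite{FTS1994} for anisotropic nearest-neighbor walks.

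\begin{theorem*}
  Let \(x\in\CC\Gamma\) be self-adjoint and not a scalar. When the regular representation is disintegrated over the spectrum of \(x\), almost every fiber is a finite sum of pairwise inequivalent irreducible representations. In particular, the commutant of \(x\) in the group von Neumann algebra of \(\Gamma\) is abelian.
\end{theorem*}

Our method resembles, notably in its use of the boundary, the scheme by which Boyer and Garncarek \cite{BoyerGarncarek2019} proved their asymptotic Schur orthogonality relations, and deduced from them the rigidity of boundary realizations. They start from an upper bound for sums of squares of matrix coefficients, valid in every tempered representation, namely property RD. A count on the group shows that in their representations this bound has exactly the right order. The outcome is an orthogonality relation, expressed through the multiplication operators of the boundary. We do not use their theorem, but our argument has three analogous steps, with their annuli replaced by the subspaces spanned by the translates of a vector over a ball. The upper bound becomes a sharp inequality between dimensions, the count becomes the computation of an Euler characteristic, and the resulting orthogonality relations are exact.

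\subsection{Organization}
\label{sec:organization}

Section~\ref{sec:setting} recalls boundary realizations and proves the facts about \(\CC\Gamma\) that we need. In Section~\ref{sec:orthogonality} we establish the orthogonality relations, and deduce that certain algebraically defined intertwiners are automatically bounded. Paschke's conjectures are proved in Section~\ref{sec:paschke}, and the variant for matrices in Section~\ref{sec:matrices}. Section~\ref{sec:applications} contains the Plancherel decomposition and a consequence for eigenvectors of random graphs.

\section{The setting}
\label{sec:setting}

\subsection{Conventions}
\label{sec:conventions}

Let \(\Gamma\) be the free group with basis \(a_{1},\dots,a_{k}\), where \(k\geq2\), and put \(S=\{a_{1}^{\pm1},\dots,a_{k}^{\pm1}\}\). We write \(\abs{g}\) for the word length, and \(B_{r}=\{g:\abs{g}\leq r\}\) for an integer \(r\geq0\). The group algebra \(\CC\Gamma\) is denoted by \(R\), and the linear span of a subset \(F\subseteq\Gamma\) by \(\CC F\).

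Modules are left modules, and elements of \(R^{n}\) are rows. The support of a row or a matrix is the union of the supports of its entries. A matrix \(X\in M_{n}(R)\) is \emph{full} if it is not a product of an \(n\times m\) matrix and an \(m\times n\) matrix over \(R\) with \(m<n\). For \(n=1\) this just means that \(X\neq0\), and a reader interested only in Paschke's conjecture may take \(n=1\) throughout.

\subsection{Tempered representations}
\label{sec:tempered}

Let \(\lambda\) be the left regular representation. A unitary representation \(\pi\) of \(\Gamma\) on a Hilbert space \(\HH\) is tempered if \(\norm{\pi(y)}\leq\norm{\lambda(y)}\) for all \(y\in R\). Direct sums of tempered representations are tempered.

For a column \(v=(v_{1},\dots,v_{n})\in\HH^{n}\) and a row \(y\in R^{n}\) we put
\begin{equation}
  y\cdot v=\sum_{j=1}^{n}\pi(y_{j})v_{j},\qquad \Ann(v)=\{y\in R^{n}:y\cdot v=0\}.
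\end{equation}
Then \(\Ann(v)\) is a submodule of \(R^{n}\), and \(\pi(X)v=0\) if and only if it contains the rows of \(X\).

For \(x\in R\), let \(\FF(x)\) be the set of states \(\phi\) of \(\Cr\) with \(\phi(x^{*}x)=0\). It is a weak-* compact face of the state space, so its extreme points are the pure states that it contains. A state with GNS representation \(\pi\) and cyclic vector \(v\) belongs to \(\FF(x)\) if and only if \(\pi(x)v=0\).

The face \(\FF(x)\) is nonempty if and only if \(x^{*}x\) is not invertible in \(\Cr\). Since \(\Cr\) has a faithful trace, this happens if and only if \(x\) is not invertible in \(\Cr\).

\subsection{Boundary realizations}
\label{sec:realizations}

The boundary \(\bd\Gamma\) is the compact space of infinite reduced words. A \emph{boundary realization} of \(\pi\), in the sense of Kuhn and Steger \cite{KuhnSteger2001}, is an equivariant isometric embedding of \(\HH\) into the space \(\HH'\) of a covariant representation \((\sigma,\rho)\) of the pair \((\Gamma,C(\bd\Gamma))\). Their definition also includes a cyclicity condition, which can always be arranged and will play no role. We identify \(\HH\) with its image in \(\HH'\).

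Every tempered representation has a boundary realization. Indeed, \(\Cr\) is a unital subalgebra of \(C(\bd\Gamma)\rtimes_{r}\Gamma\), and any representation of a \(C^{*}\)-subalgebra is contained in the restriction of a representation of the ambient algebra \cite[Proposition 2.10.2]{Dixmier1977}.

For \(a\in S\), let \(C_{a}\subseteq\bd\Gamma\) be the set of words beginning with \(a\). These clopen sets partition \(\bd\Gamma\), and \(aC_{a^{-1}}\) is the complement of \(C_{a}\). Hence the projections \(P_{a}=\rho(\one_{C_{a}})\) are mutually orthogonal and satisfy
\begin{equation}\label{eq:cones}
  \sum_{a\in S}P_{a}=1,\qquad \sigma(a)P_{a^{-1}}\sigma(a)^{-1}=1-P_{a}.
\end{equation}
Temperedness enters our arguments only through these relations.

\subsection{Subspaces of free modules}
\label{sec:subspaces}

For a finite-dimensional subspace \(J\subseteq R^{n}\) and \(a\in S\), put \(J_{a}=J\cap aJ\), so that \(aJ_{a^{-1}}=J_{a}\). Define
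\begin{equation}
  \chi(J)=\dim J-\sum_{i=1}^{k}\dim J_{a_{i}}.
\end{equation}
The next lemma is a form of the Schreier-type reduction behind the theorem of Cohn \cite{Cohn1964} and Lewin \cite{Lewin1969} that submodules of free \(R\)-modules are free.

\begin{lemma}\label{lem:generators}
  There is a subspace \(J^{0}\subseteq J\) such that \(RJ^{0}=RJ\) and \(\dim J^{0}=\chi(J)\).
\end{lemma}

\begin{proof}
  We use induction on \(\dim J\). If all the spaces \(J_{a}\) vanish, take \(J^{0}=J\). Otherwise, let \(L\) be the largest length of a word occurring in the support of an element of \(\bigcup_{b\in S}J_{b}\).

  Suppose that a word \(h\) of length \(L\) occurs in an element of \(J_{b}\). Then \(b^{-1}h\) occurs in an element of \(J_{b^{-1}}\), so \(\abs{b^{-1}h}\leq L\), and therefore \(h\) begins with \(b\). Now choose \(a\in S\) and a word \(g\) of length \(L\) occurring in an element of \(J_{a}\). By the preceding observation, \(g\) does not occur in any element of \(J_{b}\) with \(b\neq a\). The coefficient of \(g\) in a suitable entry is thus a linear functional on \(J\) which vanishes on \(J_{b}\) for every \(b\neq a\), but not on \(J_{a}\). Let \(J'\) be its kernel.

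  We have \(J=J'+J_{a}\) and \(J_{a}=aJ_{a^{-1}}\subseteq aJ'\), so \(RJ'=RJ\). The inclusion \(J_{a}\subseteq aJ'\) also gives \(J'_{a}=J'\cap J_{a}\), whence
  \begin{equation}
    \dim J'_{a^{-1}}=\dim J'_{a}=\dim J_{a}-1.
  \end{equation}
  For \(b\neq a^{\pm1}\) we have \(J_{b}\subseteq J'\) and \(J_{b}=bJ_{b^{-1}}\subseteq bJ'\), so \(J'_{b}=J_{b}\). It follows that \(\chi(J')=\chi(J)\), and we apply the inductive hypothesis to \(J'\).
\end{proof}

\subsection{Divisors}
\label{sec:divisors}

Let \((\mathcal{T},d)\) be the Cayley tree of \(\Gamma\), with edges \(\{g,ga\}\) of length one. The group acts on it isometrically by left multiplication, and a nontrivial element moves every point by at least \(1\).

For nonzero \(z\in R\), write \(\diam z\) for the diameter of \(\supp z\), and put \(r_{z}=\frac12\diam z\). Let \(c_{z}\) be the midpoint of a segment of length \(2r_{z}\) with endpoints in \(\supp z\). For every \(p\in\mathcal{T}\), the geodesic from \(p\) to one of these endpoints passes through \(c_{z}\). Taking \(p\in\supp z\), we see that \(\supp z\) lies within distance \(r_{z}\) of \(c_{z}\). Consequently,
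\begin{equation}\label{eq:center}
  \max_{h\in\supp z}d(p,h)=d(p,c_{z})+r_{z}\qquad\text{for all \(p\in\mathcal{T}\).}
\end{equation}
The following argument with extremal points is of the kind used by Delzant \cite{Delzant1997} for group algebras of hyperbolic groups.

\begin{lemma}\label{lem:extremal}
  Let \(u,z\in R\) be nonzero. Then \(uz\neq0\), and for every \(p\in\mathcal{T}\)
  \begin{equation}\label{eq:extremal}
    \max_{h\in\supp(uz)}d(p,h)=\max_{g\in\supp u}d(p,gc_{z})+r_{z}.
  \end{equation}
  In particular, the following hold.
  \begin{enumerate}
  \item If \(\supp(uz)\subseteq B_{r}\), then \(\supp(gz)\subseteq B_{r}\) for every \(g\in\supp u\).
  \item We have \(\diam(uz)\geq\diam z\), and \(\diam(uz)\geq\diam z+1\) if \(\supp u\) has more than one element.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Choose \(g\in\supp u\) maximizing \(D=d(p,gc_{z})\). By \eqref{eq:center}, all points of \(\supp(uz)\) lie within distance \(D+r_{z}\) of \(p\), and there is \(h\in\supp(gz)\) with \(d(p,h)=D+r_{z}\). If \(g'\in\supp u\) and \(h\in\supp(g'z)\), then
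  \begin{equation}
    D+r_{z}=d(p,h)\leq d(p,g'c_{z})+d(g'c_{z},h)\leq D+r_{z}.
  \end{equation}
  Thus \(g'c_{z}\) is the point of the segment \([p,h]\) at distance \(D\) from \(p\). The same holds for \(gc_{z}\), so \(g'=g\). Hence the coefficient of \(h\) in \(uz\) is nonzero, which proves \eqref{eq:extremal}.

  Assertion (1) follows by taking \(p=1\) and using \eqref{eq:center}. For (2), take \(p=c_{uz}\). The left-hand side of \eqref{eq:extremal} is then \(r_{uz}\), and if \(g,g'\in\supp u\) are distinct, one of the points \(gc_{z}\), \(g'c_{z}\) is at distance at least \(1/2\) from \(p\).
\end{proof}

By (2), the units of \(R\) are the nonzero multiples of group elements, and a nonzero left multiple of a non-unit is again a non-unit. Setting \(\Omega(x)=0\) for units, we also obtain by induction
\begin{equation}\label{eq:omega}
  \Omega(x)\leq\diam x.
\end{equation}

The last lemma of this section uses an argument from algebraic geometry, applied to filtered algebras by Bell, Heinle and Levandovskyy \cite{BHL2017}.

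\begin{lemma}\label{lem:divisors}
  A nonzero element \(x\in R\) belongs to only finitely many principal left ideals.
\end{lemma}

\begin{proof}
  Let \(\supp x\subseteq B_{r}\), and suppose that \(x=uz\). Replacing \((u,z)\) by \((ug^{-1},gz)\) for some \(g\in\supp u\) does not change \(Rz\), so we may assume that \(1\in\supp u\). By Lemma~\ref{lem:extremal}(1), we then have \(\supp z\subseteq B_{r}\) and \(\supp u\subseteq B_{2r}\). It is therefore enough to show that the Zariski closed set
  \begin{equation}
    Y=\{([u],[z])\in\PP(\CC B_{2r})\times\PP(\CC B_{r}):uz\in\CC x\}
  \end{equation}
  is finite. Embed it in \(\PP(\CC B_{2r}\otimes\CC B_{r})\) by the Segre map, and fix \(h\in\supp x\). The coefficient of \(h\) in \(uz\) is a linear form in \(u\otimes z\). It has no zeros on \(Y\), because \(R\) has no zero divisors. A closed subset of a projective space which misses a hyperplane is finite.
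\end{proof}

\section{Counting and orthogonality relations}
\label{sec:orthogonality}

We first prove an inequality satisfied by all finite-dimensional subspaces of a tempered representation, with an explicit formula for the defect. We then show by counting that the defect vanishes for the subspaces generated by a solution of \(\pi(X)v=0\).

\subsection{A trace identity}
\label{sec:trace}

Let \(\pi\) be a tempered representation on \(\HH\), and fix any boundary realization of it.

\begin{proposition}\label{prop:trace}
  Let \(W\subseteq\HH\) be a finite-dimensional subspace, and let \(U_{a}\subseteq W\), for \(a\in S\), be subspaces satisfying \(\pi(a)U_{a^{-1}}=U_{a}\). Denote by \(Q\) and \(Q_{a}\) the orthogonal projections of \(\HH'\) onto \(W\) and \(U_{a}\). Then
  \begin{equation}\label{eq:trace}
    \dim W-\sum_{i=1}^{k}\dim U_{a_{i}}=\sum_{a\in S}\norm{P_{a}(Q-Q_{a})}_{HS}^{2}.
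  \end{equation}
  In particular, the left-hand side is non-negative.
\end{proposition}

\begin{proof}
  We have \(\sigma(a)Q_{a^{-1}}\sigma(a)^{-1}=Q_{a}\), so by \eqref{eq:cones}
  \begin{equation}
    \Tr(Q_{a}P_{a})+\Tr(Q_{a^{-1}}P_{a^{-1}})=\Tr(Q_{a}P_{a})+\Tr(Q_{a}(1-P_{a}))=\dim U_{a}.
  \end{equation}
  Summing over \(a=a_{1},\dots,a_{k}\) gives \(\sum_{i}\dim U_{a_{i}}=\sum_{a\in S}\Tr(Q_{a}P_{a})\). On the other hand, \(\dim W=\sum_{a\in S}\Tr(QP_{a})\). Since \(Q-Q_{a}\) is a projection, the difference of these two expressions is the right-hand side of \eqref{eq:trace}.
\end{proof}

Note that \(\dim U_{a}\) is the sum of the squares \(\abs{\langle\pi(a)e,f\rangle}^{2}\), with \(e\) and \(f\) running through orthonormal bases of \(U_{a^{-1}}\) and \(U_{a}\). Proposition~\ref{prop:trace} is thus a bound on matrix coefficients, as is property RD in the argument of \cite{BoyerGarncarek2019}. Traces against the projections onto half-trees also underlie Linnell's work on free groups \cite{Linnell1993}. The left-hand side of \eqref{eq:trace} is a linear analogue of the star--edge entropy difference, which Backhausz and Szegedy \cite{BackhauszSzegedy2019} used to study eigenvectors of random regular graphs.

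\subsection{Orthogonality relations}
\label{sec:relations}

For \(v\in\HH^{n}\), an integer \(s\geq0\), and \(a\in S\), define
\begin{equation}
  \begin{aligned}
    W_{s}&=(\CC B_{s})^{n}\cdot v, & U_{s,a}&=\bigl(\CC(B_{s}\cap aB_{s})\bigr)^{n}\cdot v,\\
    Z_{s,a}&=W_{s}\ominus U_{s,a}, & J(s)&=\Ann(v)\cap(\CC B_{s})^{n}.
  \end{aligned}
\end{equation}
Clearly \(\pi(a)U_{s,a^{-1}}=U_{s,a}\).

\begin{theorem}[Orthogonality relations]\label{thm:orthogonality}
  Let \(X\in M_{n}(R)\) be a full matrix supported in \(B_{r}\), let \(\pi\) be tempered, and suppose that \(\pi(X)v=0\). Then for every \(s\geq r\)
  \begin{enumerate}
  \item \(\chi(J(s))=n\),
  \item \(P_{a}Z_{s,a}=0\) for all \(a\in S\), in every boundary realization of \(\pi\),
  \item there is an orthogonal decomposition
    \begin{equation}\label{eq:decomposition}
      W_{s+1}=W_{s}\oplus\bigoplus_{a\in S}\pi(a)Z_{s,a^{-1}}.
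    \end{equation}
  \end{enumerate}
\end{theorem}

\begin{proof}
  Consider the graph on \(B_{s}\) in which \(g\) is joined to \(a_{i}g\) whenever both lie in \(B_{s}\). It is a tree, since its edges are exactly the pairs formed by a nontrivial word and the word obtained by deleting its first letter. Therefore
  \begin{equation}
    \abs{B_{s}}-\sum_{i=1}^{k}\abs{B_{s}\cap a_{i}B_{s}}=1.
  \end{equation}
  The map \(y\mapsto y\cdot v\) from \((\CC B_{s})^{n}\) onto \(W_{s}\) has kernel \(J(s)\). Since \(\Ann(v)\) is a submodule, its restriction to \((\CC(B_{s}\cap aB_{s}))^{n}\) has kernel \(J(s)\cap aJ(s)\). Hence
  \begin{equation}\label{eq:count}
    \dim W_{s}-\sum_{i=1}^{k}\dim U_{s,a_{i}}=n-\chi(J(s)).
  \end{equation}

  The rows of \(X\) belong to \(J(s)\). By Lemma~\ref{lem:generators}, they lie in a submodule generated by \(\chi(J(s))\) rows, and fullness gives \(\chi(J(s))\geq n\). By Proposition~\ref{prop:trace}, the left-hand side of \eqref{eq:count} is non-negative. Both sides therefore vanish, which proves (1). Every term on the right of \eqref{eq:trace} must vanish as well, which proves (2).

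  For (3), observe that \(W_{s+1}=W_{s}+\sum_{a}\pi(a)W_{s}\), and that
  \begin{equation}\label{eq:translate}
    \pi(a)W_{s}=U_{s,a}\oplus\pi(a)Z_{s,a^{-1}}.
  \end{equation}
  Thus the subspaces in \eqref{eq:decomposition} span \(W_{s+1}\). By \eqref{eq:cones} and (2),
  \begin{equation}
    (1-P_{a})\pi(a)Z_{s,a^{-1}}=\sigma(a)P_{a^{-1}}Z_{s,a^{-1}}=0,
  \end{equation}
  so \(\pi(a)Z_{s,a^{-1}}\) lies in the range of \(P_{a}\). These subspaces are therefore mutually orthogonal, and by (2) the subspace \(\pi(a)Z_{s,a^{-1}}\) is orthogonal to \(Z_{s,a}\). By \eqref{eq:translate} it is also orthogonal to \(U_{s,a}\), and hence to all of \(W_{s}\).
\end{proof}

The decomposition \eqref{eq:decomposition} no longer mentions the boundary. It is a Markov property, which computes the inner products in \(W_{s+1}\) from those in \(W_{s}\). Extensions of positive definite functions on free groups defined by orthogonality conditions of this type were studied by Bakonyi and Timotin \cite{BakonyiTimotin2007}. Here the conditions are forced by temperedness.

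\subsection{Automatic boundedness}
\label{sec:boundedness}

We now apply the orthogonality relations to all positive combinations of two solutions, and continue them analytically to some combinations with a negative coefficient.

\begin{theorem}\label{thm:bounded}
  Let \(X\in M_{n}(R)\) be a full matrix supported in \(B_{r}\). Let \(\pi\) and \(\tilde\pi\) be tempered representations on \(\HH\) and \(\tilde\HH\), and let \(v\in\HH^{n}\) and \(w\in\tilde\HH^{n}\) satisfy \(\pi(X)v=0\) and \(\tilde\pi(X)w=0\). Assume that
  \begin{equation}\label{eq:inclusion}
    \Ann(v)\cap(\CC B_{r})^{n}\subseteq\Ann(w).
  \end{equation}
  Then there is a bounded intertwiner \(T\colon\HH\to\tilde\HH\) with \(Tv_{j}=w_{j}\) for \(j=1,\dots,n\).
\end{theorem}

\begin{proof}
  Let \(M=R^{n}/(\Ann(v)\cap\Ann(w))\), and let \(M_{s}\) and \(N_{s,a}\) be the images in \(M\) of \((\CC B_{s})^{n}\) and \((\CC(B_{s}\cap aB_{s}))^{n}\). For real \(t\), the formula
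  \begin{equation}
    \beta_{t}(y,y')=\langle y\cdot v,y'\cdot v\rangle+t\langle y\cdot w,y'\cdot w\rangle
  \end{equation}
  defines a \(\Gamma\)-invariant Hermitian form on \(M\). By \eqref{eq:inclusion}, \(\beta_{0}\) is positive definite on the finite-dimensional space \(M_{r}\). Hence there is \(\epsilon>0\) such that \(\beta_{t}\) is positive definite on \(M_{r}\) for all \(t>-\epsilon\). We claim that the same holds on every \(M_{s}\) with \(s\geq r\), with the same \(\epsilon\).

  Suppose that the claim holds for some \(s\geq r\). For \(t>-\epsilon\), let \(E_{a}^{t}\) be the \(\beta_{t}\)-orthogonal projection of \(M_{s}\) onto the \(\beta_{t}\)-orthogonal complement of \(N_{s,a}\) in \(M_{s}\). In a fixed basis, its entries are rational functions of \(t\) without poles in \((-\epsilon,\infty)\).

  For \(t>0\), the map \(y\mapsto y\cdot(v\oplus\sqrt{t}\,w)\) embeds \((M,\beta_{t})\) isometrically and equivariantly in the tempered representation \(\pi\oplus\tilde\pi\). It carries \(M_{s}\) and \(N_{s,a}\) onto the spaces \(W_{s}\) and \(U_{s,a}\) associated with \(v\oplus\sqrt{t}\,w\), which is annihilated by \(X\). Thus Theorem~\ref{thm:orthogonality}(3) gives
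  \begin{equation}\label{eq:continued}
    \beta_{t}(aE^{t}_{a^{-1}}y,\,y')=0,\qquad \beta_{t}(aE^{t}_{a^{-1}}y,\,bE^{t}_{b^{-1}}y')=0
  \end{equation}
  for all \(y,y'\in M_{s}\) and distinct \(a,b\in S\). The left-hand sides are rational functions of the real variable \(t\), so \eqref{eq:continued} remains valid for all \(t>-\epsilon\).

  For any such \(t\) we have \(M_{s}=N_{s,a^{-1}}+E^{t}_{a^{-1}}M_{s}\) and \(aN_{s,a^{-1}}=N_{s,a}\subseteq M_{s}\). Therefore
  \begin{equation}
    M_{s+1}=M_{s}+\sum_{a\in S}aE^{t}_{a^{-1}}M_{s}.
  \end{equation}
  The summands are mutually \(\beta_{t}\)-orthogonal by \eqref{eq:continued}. By invariance and the inductive hypothesis, \(\beta_{t}\) is positive definite on each of them. It is therefore positive definite on \(M_{s+1}\), and the claim follows.

  Letting \(t\) tend to \(-\epsilon\), we obtain \(\epsilon\norm{y\cdot w}^{2}\leq\norm{y\cdot v}^{2}\) for all \(y\in R^{n}\). Hence \(y\cdot v\mapsto y\cdot w\) is a well-defined bounded equivariant map. We extend it by continuity to the closure of \(R^{n}\cdot v\), and by zero to the orthogonal complement.
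\end{proof}

\section{Paschke's conjecture}
\label{sec:paschke}

\subsection{Finiteness of the set of pure states}
\label{sec:finiteness}

We return to the case \(n=1\). The first step is to attach a right divisor of \(x\) to every vector that \(x\) annihilates.

\begin{lemma}\label{lem:principal}
  Let \(x\in R\) be nonzero, let \(\pi\) be tempered, and let \(\pi(x)v=0\). Then \(\Ann(v)\) is a principal left ideal.
\end{lemma}

\begin{proof}
  Let \(\supp x\subseteq B_{r}\). For \(s\geq r\) we have \(\chi(J(s))=1\) by Theorem~\ref{thm:orthogonality}(1), so the left ideal \(RJ(s)\) is principal by Lemma~\ref{lem:generators}. These ideals contain \(x\) and increase to \(\Ann(v)\). By Lemma~\ref{lem:divisors}, the sequence is eventually constant.
\end{proof}

\begin{theorem}\label{thm:main}
  Let \(x\in R\) be nonzero. Then \(\FF(x)\) contains finitely many pure states \(\phi_{1},\dots,\phi_{m}\), where
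  \begin{equation}
    m\leq\Omega(x)\leq\diam x.
  \end{equation}
  Their GNS representations \(\pi_{1},\dots,\pi_{m}\) are pairwise inequivalent, and \(\ker\pi_{j}(x)\) is one-dimensional for each \(j\). Every state in \(\FF(x)\) is a convex combination of the \(\phi_{j}\), and its GNS representation is the direct sum of some of the \(\pi_{j}\), each occurring once.
\end{theorem}

\begin{proof}
  Let \(\phi,\phi'\in\FF(x)\) be pure states with cyclic vectors \(v,v'\), and suppose that \(\Ann(v)=\Ann(v')\). Theorem~\ref{thm:bounded} provides an intertwiner \(T\) with \(Tv=v'\). By Schur's lemma, \(T^{*}T\) is a scalar, and this scalar is \(1\) because \(v\) and \(v'\) are unit vectors. Hence \(\phi=\phi'\). A pure state in \(\FF(x)\) is therefore determined by the annihilator of its cyclic vector. By Lemmas~\ref{lem:principal} and \ref{lem:divisors}, there are only finitely many such states, say \(\phi_{1},\dots,\phi_{m}\), with cyclic vectors \(v_{1},\dots,v_{m}\).

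  In an irreducible representation, non-proportional unit vectors define distinct pure states. It follows that \(\dim\ker\pi(x)\leq1\) for every irreducible tempered \(\pi\), and consequently that the \(\pi_{j}\) are pairwise inequivalent.

  To bound \(m\), we may assume that \(m\geq1\). Put \(I_{0}=R\) and \(I_{j}=\Ann(v_{1}\oplus\dots\oplus v_{j})\). By Lemma~\ref{lem:principal}, we have \(I_{j}=Rz_{j}\) for some \(z_{j}\), and we take \(z_{0}=1\). The chain \(I_{0}\supseteq I_{1}\supseteq\dots\supseteq I_{m}\) is strictly decreasing. Indeed, \(I_{1}\neq R\) since \(v_{1}\neq0\). If \(I_{j-1}=I_{j}\) for some \(j\geq2\), then \(I_{j-1}\subseteq\Ann(v_{j})\), and Theorem~\ref{thm:bounded} yields a nonzero intertwiner from \(\pi_{1}\oplus\dots\oplus\pi_{j-1}\) to \(\pi_{j}\), which is impossible. Hence \(z_{j}=u_{j}z_{j-1}\) with non-units \(u_{j}\). Since \(x\in I_{m}\), for some \(u\in R\) we have
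  \begin{equation}
    x=(uu_{m})u_{m-1}\cdots u_{1}.
  \end{equation}
  This is a product of \(m\) non-units, so \(m\leq\Omega(x)\). The second inequality is \eqref{eq:omega}.

  Finally, by the Krein--Milman theorem every \(\phi\in\FF(x)\) has the form \(\sum t_{j}\phi_{j}\) with \(t_{j}\geq0\). It is the vector state of \(\bigoplus\sqrt{t_{j}}\,v_{j}\) in the sum of those \(\pi_{j}\) for which \(t_{j}>0\). This vector is cyclic, since the summands are irreducible and pairwise inequivalent.
\end{proof}

Together with the criterion for \(\FF(x)\) to be nonempty, this gives the following.

\begin{corollary}\label{cor:irreducible}
  If \(x\in R\) is irreducible and not invertible in \(\Cr\), then \(\FF(x)\) consists of a single state, and this state is pure.
\end{corollary}

\begin{remark}
  The bound by the diameter is sharp. For \(x=a_{1}^{d}-1\), the sets \(\FF(a_{1}-\omega)\) with \(\omega^{d}=1\) are \(d\) disjoint nonempty closed faces of \(\FF(x)\), and each of them contains a pure state.
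\end{remark}

\begin{remark}
  The regular representation of \(\Gamma\) has no irreducible subrepresentations. Theorem~\ref{thm:main} therefore contains the fact, due to Linnell \cite{Linnell1993}, that \(\lambda(x)\) is injective for every nonzero \(x\in R\).
\end{remark}

\subsection{Linear combinations of the generators}
\label{sec:linear}

The next corollary proves the uniqueness conjectured in \cite{Paschke2002}, and extends the theorem of \cite{KuhnSteger2003} from the endpoints to the whole spectrum. The coefficients are arbitrary complex numbers.

\begin{corollary}\label{cor:linear}
  Let \(y=\sum_{a\in S}c_{a}a\), and suppose that \(\supp y\) is not contained in \(\{b,b^{-1}\}\) for any \(b\in S\). Then \(y-t\) is irreducible for every \(t\in\CC\). Consequently, for every \(t\) in the spectrum of \(\lambda(y)\), there is up to equivalence exactly one irreducible tempered representation in which \(y\) has the eigenvalue \(t\), and this eigenvalue is simple.
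\end{corollary}

\begin{proof}
  The element \(y-t\) is a non-unit supported in \(B_{1}\). Suppose that \(y-t=uz\) with non-units \(u\) and \(z\). Lemma~\ref{lem:extremal}(2) gives \(\diam z=1\), so \(\supp z=\{h,hb\}\) for some \(h\in\Gamma\) and \(b\in S\). By Lemma~\ref{lem:extremal}(1), for every \(g\in\supp u\) the edge \(\{gh,ghb\}\) lies in \(B_{1}\). It must then be \(\{1,b\}\) or \(\{b^{-1},1\}\). Hence \(\supp(y-t)\subseteq\{b^{-1},1,b\}\), contrary to the assumption. The remaining assertions follow from Theorem~\ref{thm:main} and Corollary~\ref{cor:irreducible}.
\end{proof}

For a multiple of a single generator the same conclusion follows directly from Theorem~\ref{thm:main}, since then \(\diam(y-t)\leq1\).

\section{Matrices and virtually free groups}
\label{sec:matrices}

For matrices the kernels can have any finite dimension, as the example of \(\operatorname{diag}(x,\dots,x)\) shows. The total dimension is nevertheless finite.

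\begin{theorem}\label{thm:matrices}
  Let \(X\in M_{n}(R)\) be a full matrix supported in \(B_{r}\). Then
  \begin{equation}
    \sum_{\pi}\dim\ker\pi(X)\leq n(\abs{B_{r}}-1),
  \end{equation}
  where \(\pi\) runs through the equivalence classes of irreducible tempered representations.
\end{theorem}

\begin{proof}
  Choose finitely many pairwise inequivalent irreducible tempered representations \(\pi\), and a finite linearly independent family in each of the spaces \(\ker\pi(X)\). List all these columns as \(v^{1},\dots,v^{m}\), and put
  \begin{equation}
    K_{0}=(\CC B_{r})^{n},\qquad K_{j}=K_{0}\cap\Ann(v^{1}\oplus\dots\oplus v^{j}).
  \end{equation}
  We have \(K_{1}\neq K_{0}\), since \(v^{1}\neq0\). Suppose that \(K_{j-1}=K_{j}\) for some \(j\geq2\). By Theorem~\ref{thm:bounded}, some intertwiner maps \(v^{1}\oplus\dots\oplus v^{j-1}\) to \(v^{j}\). By Schur's lemma, \(v^{j}\) is then a linear combination of the preceding columns chosen in the same representation, which is a contradiction.

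  Thus the spaces \(K_{j}\) strictly decrease. The last one contains the rows of \(X\), which are linearly independent because \(X\) is full. Hence \(m\leq n\abs{B_{r}}-n\).
\end{proof}

If \(\lambda(X)\) is injective on \(\ell^{2}(\Gamma)^{n}\), then \(X\) is full. Indeed, for \(m<n\) an equivariant bounded operator \(\ell^{2}(\Gamma)^{n}\to\ell^{2}(\Gamma)^{m}\) has a kernel of positive von Neumann dimension.

For example, let \(H\) be a periodic operator of finite range on the universal cover of a finite graph with fundamental group \(\Gamma\). It is given by a matrix over \(R\). Theorem~\ref{thm:matrices} says that at every energy \(t\) which is not an \(\ell^{2}\)-eigenvalue, the equation \(\pi(H)v=tv\) has only finitely many independent solutions in all the irreducible tempered representations together, just as in the Floquet theory of periodic operators on \(\ZZ\).

\begin{corollary}
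  Let \(\Lambda\) be a group containing \(\Gamma\) as a subgroup of finite index, and let \(X\in M_{n}(\CC\Lambda)\) act injectively on \(\ell^{2}(\Lambda)^{n}\). Then \(\sum_{\pi}\dim\ker\pi(X)<\infty\), where \(\pi\) runs through the classes of irreducible tempered representations of \(\Lambda\).
\end{corollary}

\begin{proof}
  Let \(q\) be the index. A choice of coset representatives gives a matrix \(\tilde X\in M_{nq}(R)\) such that \((\Ind_{\Gamma}^{\Lambda}\theta)(X)\) is unitarily equivalent to \(\theta(\tilde X)\) for every unitary representation \(\theta\) of \(\Gamma\). Taking \(\theta=\lambda\), we see that \(\tilde X\) is full.

  The restriction to \(\Gamma\) of an irreducible tempered representation \(\pi\) of \(\Lambda\) is a finite sum of irreducible tempered representations. By Frobenius reciprocity, \(\pi\) is contained in \(\Ind_{\Gamma}^{\Lambda}\theta\) for any summand \(\theta\). Inequivalent irreducible subrepresentations are orthogonal, so the sum in the statement is at most \(\sum_{\theta}\dim\ker\theta(\tilde X)\). This is finite by Theorem~\ref{thm:matrices}.
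\end{proof}

\section{Application to spectral theory}
\label{sec:applications}

\subsection{Decomposition of the regular representation}
\label{sec:plancherel}

Let \(L(\Gamma)\) be the group von Neumann algebra, with its trace \(\tau\). For a self-adjoint \(x\in R\), let \(W^{*}(x)\subseteq L(\Gamma)\) be the von Neumann algebra generated by \(x\), and let \(\nu\) be the spectral measure of \(x\) with respect to \(\tau\). We identify \(W^{*}(x)\) with \(L^{\infty}(\nu)\).

\begin{theorem}\label{thm:plancherel}
  Let \(x\in R\) be self-adjoint and not a scalar. There is a decomposition
  \begin{equation}
    \lambda\cong\int^{\oplus}\pi_{t}\,d\nu(t),
  \end{equation}
  in which right multiplication by \(x\) acts on the fiber over \(t\) as the scalar \(t\), and almost every \(\pi_{t}\) is a direct sum of at most \(\Omega(x-t)\) pairwise inequivalent irreducible representations. The commutant of \(x\) in \(L(\Gamma)\) is abelian, and hence maximal abelian. If \(x-t\) is irreducible for \(\nu\)-almost every \(t\), this commutant equals \(W^{*}(x)\).
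\end{theorem}

\begin{proof}
  Let \(E\colon L(\Gamma)\to L^{\infty}(\nu)\) be the trace-preserving conditional expectation. For each \(g\in\Gamma\) choose a Borel representative \(t\mapsto\phi_{t}(g)\) of \(E(g)\), and extend \(\phi_{t}\) linearly to \(R\). For almost every \(t\) we have \(\phi_{t}(1)=1\), \(\phi_{t}(x)=t\), \(\phi_{t}(x^{2})=t^{2}\), and
  \begin{equation}
    0\leq\phi_{t}(y^{*}y)\leq\norm{\lambda(y)}^{2}
  \end{equation}
  for all \(y\) in the countable set of elements with coefficients in \(\QQ(i)\). For such \(t\), the functional \(\phi_{t}\) extends to a state of \(\Cr\), which lies in \(\FF(x-t)\). Let \(\pi_{t}\) be its GNS representation, with cyclic vector \(v_{t}\). By Theorem~\ref{thm:main}, \(\pi_{t}\) has the asserted form, and in particular its commutant is abelian.

  For \(y,y'\in R\) and \(f,f'\in L^{\infty}(\nu)\) we have
  \begin{equation}
    \tau\bigl((y'f'(x))^{*}\,yf(x)\bigr)=\int f(t)\overline{f'(t)}\,\langle\pi_{t}(y)v_{t},\pi_{t}(y')v_{t}\rangle\,d\nu(t).
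  \end{equation}
  The assignment \(yf(x)\mapsto(f(t)\pi_{t}(y)v_{t})_{t}\) thus extends to a unitary operator from \(\ell^{2}(\Gamma)\) onto the direct integral of the spaces of the \(\pi_{t}\). It carries \(\lambda\) to \(\int^{\oplus}\pi_{t}\,d\nu(t)\), and the right multiplications by \(W^{*}(x)\) to the diagonal operators.

  Right multiplication by an element of \(L(\Gamma)\) commuting with \(x\) commutes both with \(\lambda(\Gamma)\) and with the diagonal operators. It is therefore decomposable, and almost all its fibers lie in the commutants of the \(\pi_{t}\). Any two such operators commute. If almost every \(\pi_{t}\) is irreducible, they are all diagonal.
\end{proof}

By Corollary~\ref{cor:linear}, the last assertion applies to every self-adjoint linear combination of the elements of \(S\) involving at least two generators. This includes the operators studied in \cite{Pytlik1981,FTP1982,FTS1994}.

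\subsection{Eigenvectors of random graphs}
\label{sec:eigenvectors}

A sequence of finite-dimensional unitary representations \(\pi_{N}\) of \(\Gamma\) \emph{converges strongly} if \(\norm{\pi_{N}(y)}\to\norm{\lambda(y)}\) for all \(y\in R\). This holds almost surely for independent Haar unitaries, by Collins and Male \cite{CollinsMale2014}. It holds in probability for independent uniform permutations acting on the functions with zero sum, by Bordenave and Collins \cite{BordenaveCollins2019}.

\begin{corollary}
  Let \(\pi_{N}\) converge strongly, let \(x\in R\) be irreducible, and let \(v_{N}\) be unit vectors with \(\norm{\pi_{N}(x)v_{N}}\to0\). Then \(\FF(x)\) consists of one state \(\phi\), and
  \begin{equation}
    \lim_{N\to\infty}\langle\pi_{N}(g)v_{N},v_{N}\rangle=\phi(g)\qquad\text{for every \(g\in\Gamma\).}
  \end{equation}
\end{corollary}

\begin{proof}
  Let \(\psi\) be a pointwise limit of a subsequence of the positive definite functions \(g\mapsto\langle\pi_{N}(g)v_{N},v_{N}\rangle\). Strong convergence gives \(\abs{\psi(y)}\leq\norm{\lambda(y)}\) for \(y\in R\), so \(\psi\) extends to a state of \(\Cr\). Moreover, \(\psi(x^{*}x)=0\). Thus \(\FF(x)\) is nonempty, and by Corollary~\ref{cor:irreducible} it equals \(\{\psi\}\).
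\end{proof}

For instance, let \(x=\sum_{a\in S}a-t\), with \(t\) in the spectrum of the \(2k\)-regular tree. The unique state in \(\FF(x)\) is then the spherical function with eigenvalue \(t\) \cite{FTP1982}. Hence, in a random \(2k\)-regular Schreier graph, the correlation of a nontrivial eigenvector with its translate by any fixed word is asymptotically given by the spherical function. This holds for every eigenvector, and without averaging over the words of a given length.

\end{document}
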